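\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ui}{u^{\mathrm{in}}}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bw}{\mathbf w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\begin{document}

\title{The Nonlinear Equations of Bubbly Liquids\\ as a Limit of the Free-Boundary Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sound of finite amplitude in a dilute bubbly liquid is commonly described by the van Wijngaarden--Caflisch equations, in which a wave equation is coupled to a field of Rayleigh--Plesset oscillators. We derive these equations from the three-dimensional irrotational compressible Euler equations with free boundaries and surface tension. The bubbles have size $\e$, their Minnaert frequencies are of order one, and their number may reach the critical order $1/\e$. No symmetry is imposed, and the incident wave may change the radii by arbitrarily large factors. We first show that the effective equations have global solutions for large data. We then prove that, on any given time interval and for small $\e$, the free-boundary problem has a classical solution in which every bubble stays nearly spherical and acts as a nonlinear point scatterer. Finally, we show that the pressure and all the individual radii converge to the solution of the effective equations. The result covers random and polydisperse clouds, as well as bubble screens.
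\end{abstract}

\section{Introduction}

A gas bubble in a liquid scatters sound very strongly near its Minnaert frequency, although it is much smaller than the wavelength. This effect is central in underwater acoustics, in ultrasound imaging and in the design of metamaterials. If the bubbles have size $\e$ and the bulk modulus of the gas is of order $\e^2$, the Minnaert frequency is of order one, and two regimes are of interest:
\begin{itemize}
\item \emph{Few bubbles.} Each of them acts as a resonant point scatterer; see \cite{AFGLZ}, \cite{MPS}, \cite{LS1}.
\item \emph{A cloud of about $1/\e$ bubbles.} The volume fraction is only of order $\e^2$, but the cloud changes the wave at leading order and acts as a dispersive medium; see \cite{Foldy}, \cite{ACCS}, \cite{MS}, and \cite{AZ} for a related scaling.
\end{itemize}
The rigorous works just quoted deal with a linear transmission problem on fixed interfaces. The physical problem has free boundaries, and it is strongly nonlinear once the acoustic pressure is comparable with the ambient one. For this situation van Wijngaarden \cite{vW} proposed effective equations, which Caflisch, Miksis, Papanicolaou and Ting \cite{CMPT} derived formally from the equations of the fluid. The purpose of this paper is to prove that derivation.

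\subsection{A cloud of micro-bubbles in a compressible liquid}

The liquid is inviscid and barotropic, with velocity $\nabla\Phi$. Its enthalpy is $H=-\partial_t\Phi-\frac12|\nabla\Phi|^2$, its excess pressure is $\Pi(H)$ and its density is $\rho=\Pi'(H)$. The function $\Pi$ is smooth near $0$, with $\Pi(0)=0$ and $\Pi'(0)=\Pi''(0)=1$; thus the density and the sound speed at rest equal one.

Fix a closed ball $D\subset\R^3$ and a compact interval $I\subset(0,\infty)$. The bubbles $\Omega^\e_j(t)$, $1\le j\le N$, are initially balls with distinct centres $x_j\in D$ and radii $\e a_j$, $a_j\in I$. The ambient pressure is $\e^2p_0>0$ and the surface tension is $\e^3\sigma>0$. As in \cite{CMPT}, the gas in each bubble has a uniform pressure, given by a polytropic law with exponent $\gamma>1$. We set
\[
P_a(v):=\Big(p_0+\frac{2\sigma}a\Big)\Big(\frac{4\pi a^3}{3v}\Big)^{\gamma}-p_0 .
\]
Sound is emitted by a source $s\in C_c^\infty((0,\infty)\times(\R^3\setminus D))$. With $\Omega^\e_{\rm ex}(t)$ denoting the liquid region, the problem is
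\begin{equation}\label{euler}
\begin{cases}
\partial_t\rho+\dv(\rho\nabla\Phi)=\e^2s&\text{in }\Omega^\e_{\rm ex}(t),\\
V_n=\partial_n\Phi,\qquad \Pi(H)+\e^3\sigma\kappa=\e^2P_{a_j}\big(\e^{-3}|\Omega_j^\e(t)|\big)&\text{on }\partial\Omega_j^\e(t),\\
\Phi=0,\qquad\Omega^\e_j(t)=B(x_j,\e a_j)&\text{for }t\le0 .
\end{cases}
\end{equation}
Here $n$ is the unit normal pointing into the liquid, $V_n$ is the normal velocity of the interface and $\kappa=\dv n$. The source is normalized so that the acoustic and ambient pressures have the same order, and \emph{no smallness of $s$ is assumed}. We write $p^\e:=\e^{-2}\Pi(H)$.

Fix $\beta\in(4/3,2]$ and $\Lambda\ge1$, and let $d_{ij}:=|x_i-x_j|$. A configuration is called \emph{admissible} if
\begin{equation}\label{adm}
\e N\le\Lambda,\qquad \max_j\ \e\sum_{i\ne j}d_{ij}^{-\beta}\le\Lambda .
\end{equation}
For a suitable $\Lambda$, this holds with $\beta=2$ if $d_{ij}\ge c\,\e^{1/3}$, and with any $\beta<2$ for a planar lattice of mesh $\e^{1/2}$. For $\lfloor1/\e\rfloor$ independent points with a common bounded density, it holds with any $\beta<3/2$ and with probability tending to one (see Subsection \ref{random}).

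\subsection{The reduced models}

A function is called \emph{causal} if it vanishes for $t\le0$. The incident wave $\ui$ is the causal solution of $(\Delta-\partial_t^2)\ui=s$. A spherical bubble exposed to a causal potential $u(t)$, that is, to the pressure $-\dot u$, obeys the Rayleigh--Plesset equation
\begin{equation}\label{RP}
R\ddot R+\tfrac32\dot R^2=Q_a(R)+\dot u,\qquad Q_a(R):=P_a\big(\tfrac{4\pi}3R^3\big)-\frac{2\sigma}R,
\end{equation}
with $R=a$ for $t\le 0$. We denote the solution by $R_a[u]$ and put $q_a[u]:=R^2\dot R$. By Lemma \ref{ode} below, both are defined for all times and for every continuous causal $u$.

The \emph{nonlinear Foldy--Lax system} is
\begin{equation}\label{FL}
u_j(t)=\ui(t,x_j)-\e\sum_{i\ne j}\frac{q_i(t-d_{ij})}{d_{ij}},\qquad q_j:=q_{a_j}[u_j],\quad R_j:=R_{a_j}[u_j].
\end{equation}
Since the delays are positive, it has a unique causal solution, which is global and smooth. Its continuous counterpart, for a positive measure $\mu$ on $D\times I$ describing the positions and sizes of the bubbles, is
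\begin{equation}\label{eff}
u(t,x)=\ui(t,x)-\int\frac{q_a[u(\cdot,x')](t-|x-x'|)}{|x-x'|}\,d\mu(x',a).
\end{equation}
In terms of $p:=-\partial_tu$ and $R(t,x,a):=R_a[u(\cdot,x)](t)$, this reads
\begin{equation}\label{vWC}
\begin{cases}
\partial_t^2p-\Delta p=\partial_ts+\dfrac{4\pi}3\,\partial_t^2\displaystyle\int_IR^3\,\mu(\cdot,da),\\[2mm]
R\,\partial_t^2R+\frac32(\partial_tR)^2=Q_a(R)-p .
\end{cases}
\end{equation}
These are the \emph{van Wijngaarden--Caflisch equations}, in their polydisperse form \cite{CP}.

\subsection{The main results}

All constants may depend on the fixed data $\Pi,p_0,\sigma,\gamma,D,I,\beta,\Lambda,s$.

\begin{quotation}
1. Global solutions of the effective equations
\end{quotation}

\begin{theorem}\label{Th1}
Assume that
\begin{equation}\label{mu}
\mu(D\times I)\le\Lambda',\qquad\sup_{x\in\R^3}\int|x-x'|^{-4/3}\,d\mu(x',a)\le\Lambda' .
\end{equation}
Then \eqref{eff} has a unique continuous causal solution on $\R\times\R^3$. All its time derivatives are continuous. For $t\le T$, the functions $|u|$, $R$ and $1/R$ are bounded by a constant depending only on $T$ and $\Lambda'$.
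\end{theorem}

Thus collective focusing cannot drive a radius to zero in finite time. Local existence for related models, with a damped nonlinear wave equation, is proved in \cite{NR}. We do not know of an earlier global result for large data.

\begin{quotation}
2. Bubbles as nonlinear point scatterers
\end{quotation}

Let
\begin{equation}\label{delta}
\delta:=N^{1/2}\e^{2-2/\beta},\qquad p^{\rm pt}(t,x):=-\partial_t\ui(t,x)+\e\sum_j\frac{\dot q_j(t-|x-x_j|)}{|x-x_j|}.
\end{equation}
By \eqref{adm}, $\delta\le\Lambda^{1/2}\e^{3/2-2/\beta}$, which tends to zero with $\e$.

\begin{theorem}\label{Th2}
For every $T>0$ and $n\in\mathbb N$ there are $\e_0,C>0$ with the following property. For $\e<\e_0$ and any admissible configuration, \eqref{euler} has a classical solution for $t\le T$, with
\[
\Omega^\e_j(t)=\{x_j+\e r\theta:\ \theta\in\mathbb S^2,\ 0\le r<r_j(t,\theta)\},
\]
and
\begin{equation}\label{main}
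\sum_{j=1}^N\|r_j-R_j\|^2_{C^n([0,T]\times\mathbb S^2)}\le C\delta^2,\qquad
\sup_{t\le T}\|p^\e-p^{\rm pt}\|_{L^2(\Omega^\e_{\rm ex}(t))}\le C\e^{1/2}\delta .
\end{equation}
It is unique among the solutions of this form with sufficiently high Sobolev regularity.
\end{theorem}

For $N=1$ one may take $\beta=2$. The scattered wave then has size $\e$ and the remainder is $O(\e^{3/2})$. Linearizing \eqref{RP} at $R=a$ gives, at frequency $\omega$, the scattered potential
\[
\frac{\e\,\omega^2\,4\pi a}{\omega_M^2-\omega^2}\,\ui(x_1)\,\frac{e^{i\omega|x-x_1|}}{4\pi|x-x_1|},\qquad\omega_M^2=\frac{3\gamma}{a^2}\Big(p_0+\frac{2\sigma}a\Big)-\frac{2\sigma}{a^3}.
\]
This is the non-resonant formula of Mantile, Posilicano and Sini \cite[Theorem 1.2]{MPS} for a ball, with the capillary correction to $\omega_M$. Theorem \ref{Th2} is a nonlinear, many-bubble counterpart of their expansion in the time domain.

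For a single bubble in a compressible liquid, the linearized free-boundary problem is studied in \cite{SW} and \cite{LS2}, and the nonlinear spherical problem near equilibrium in \cite{Zou}. For bounded liquid bodies with surface tension, local well-posedness and the incompressible limit are proved in \cite{CHS} and \cite{DL}. In our setting the Mach number tends to zero while the number of free boundaries tends to infinity.

\begin{quotation}
3. Derivation of the van Wijngaarden--Caflisch equations
\end{quotation}

\begin{theorem}\label{Th3}
Consider a sequence of admissible configurations with $\e\to0$ such that $\mu_\e:=\e\sum_j\delta_{(x_j,a_j)}$ converges weakly to $\mu$. Then $\mu$ satisfies \eqref{mu}. Let $(p,R)$ be the corresponding solution of \eqref{vWC}. For every $T>0$,
\[
\max_j\sup_{t\le T,\ \theta\in\mathbb S^2}|r_j(t,\theta)-R(t,x_j,a_j)|\to0,\qquad
\sup_{t\le T}\|p^\e-p\|_{L^2(\Omega^\e_{\rm ex}(t))}\to0 .
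\]
Moreover, uniformly for $t\le T$ and $x\in\Omega^\e_{\rm ex}(t)$,
\begin{equation}\label{ptw}
|p^\e(t,x)-p(t,x)|\le\frac{C\e}{\min_j|x-x_j|}+o(1).
\end{equation}
\end{theorem}

For $\lfloor1/\e\rfloor$ independent samples $(x_j,a_j)$ of a probability measure $\mu$ whose spatial marginal has a bounded density, these limits therefore hold in probability.

The derivation in \cite{CMPT} postulates that the bubbles remain spherical and that each of them feels only the mean field (Foldy's approximation). Both properties are conclusions here. The effective media justified in \cite{AZ}, \cite{ACCS} and \cite{MS} are linear. A nonlinear averaged model is derived in \cite{HMS} for a one-dimensional viscous flow, while \cite{BGV} and \cite{LH} construct solutions for a fixed number of bubbles constrained to be spherical. To our knowledge, Theorem \ref{Th3} is the first rigorous derivation of \eqref{vWC} from a fluid model.

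\subsection{Approach and perspectives}

After dilation by $1/\e$, the bubbles have unit size and are far apart. A superposition of retarded monopoles then solves the problem up to an error whose square, \emph{summed over all the bubbles}, is $O(\delta^2)$. A single energy estimate can therefore control every bubble, provided that its constants depend on neither $\e$ nor $N$. Section \ref{S2} gives such an estimate. In Section \ref{S4} we combine it with Alinhac's good unknown \cite{Ali} and a Nash--Moser iteration with an approximate inverse \cite{Moser}, \cite{Zeh}.

The reduced models are studied in Section \ref{S3}. A Lyapunov function shows that the response of a bubble grows at most like the power $3/2$ of the potential. This growth is subcritical for the energy on light cones, which we use as J\"orgens \cite{Jor} did for semilinear wave equations.

Our constants are not uniform as $T\to\infty$ or $\sigma\to0$. We do not treat vorticity, viscosity or the motion of the gas inside the bubbles. Times of order $1/\e$, on which an isolated bubble radiates its energy, would require control of the parametric instabilities of its shape.

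\subsection{Notation}

\noindent$\cdot$ $C$ and $c$ are positive constants. They may depend on $T$ and on the number of derivatives involved, but not on $\e$ or on the admissible configuration. We write $f\lesssim g$ for $f\le Cg$.\medskip

\noindent$\cdot$ $y_j:=x_j/\e$, $\Gamma_j:=\partial B(y_j,1)\simeq\mathbb S^2$, $\Gamma:=\bigcup_j\Gamma_j$ and $Y:=\R^3\setminus\bigcup_j\overline{B(y_j,1)}$. The unit normal $\nu$ on $\Gamma$ points into $Y$.\medskip

\noindent$\cdot$ $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ are the real scalar products of $L^2(Y)$ and $L^2(\Gamma)$, with norms $\|\cdot\|$ and $\|\cdot\|_\Gamma$.\medskip

\noindent$\cdot$ $Y_T:=(-\infty,T)\times Y$ and $\Gamma_T:=(-\infty,T)\times\Gamma$. A function on these sets is \emph{regular} if it is causal and belongs to $H^k$ for every $k$.\medskip

\noindent$\cdot$ $j(x)$ is the index of a centre nearest to $x$. Since $d_{i\,j(x)}\le2|x-x_i|$, \eqref{adm} gives
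\begin{equation}\label{sum}
\e\sum_{i\ne j(x)}|x-x_i|^{-\alpha}\le5\Lambda,\qquad x\in\R^3,\quad0\le\alpha\le\beta .
\end{equation}

\section{The main energy estimate}\label{S2}

Fix $r_*>1$ and a smooth function $\chi(r)$ which equals $1$ near $r=1$ and vanishes near $[r_*,\infty)$. By \eqref{adm}, $|y_i-y_j|\ge(\Lambda\e^{\beta-1})^{-1/\beta}$, so the balls $B(y_j,2r_*)$ are disjoint for small $\e$. Let $\cN:=Y\cap\bigcup_jB(y_j,r_*)$. Functions on $\Gamma$ are extended to $\cN$ as constants along rays, and $\chi$ stands for $\chi(|y-y_j|)$ near $y_j$. Lemma \ref{hardy} in the Appendix states that
\begin{equation}\label{H}
\|\psi\|_{L^2(\cN)}+\|\psi\|_{H^{1/2}(\Gamma)}+\|\psi\|_{L^6(Y)}\lesssim\|\nabla\psi\|,\qquad\psi\in H^1(Y).
\end{equation}
Let $H_\e^{-1}$ be the dual of $H^1(Y)$ with the norm $(\|\nabla\psi\|^2+\e^2\|\psi\|^2)^{1/2}$. By \eqref{H},
\begin{equation}\label{dual}
\|g\|_{H^{-1}_\e}\lesssim\|g\|_{L^2(\cN)}+\e^{-1}\|g\|_{L^2(Y\setminus\cN)},\qquad\|\dv\mathbf g\|_{H_\e^{-1}}\lesssim\|\mathbf g\|_{H^1(Y)}.
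\end{equation}
For $Z=(\psi,z)$ and $f=(f_0,f_1,f_2)$ we set
\begin{align*}
\|Z\|_k&:=\|\nabla\psi\|_{H^k(Y_T)}+\e\|\psi\|_{H^k(Y_T)}+\|z\|_{H^k(\Gamma_T)}+\|\nabla_\Gamma z\|_{H^k(\Gamma_T)},\\
|f|_k&:=\|f_0\|_{H^k(Y_T)}+\|f_0\|_{H^k(-\infty,T;H^{-1}_\e)}+\|f_1\|_{H^k(\Gamma_T)}+\|f_2\|_{H^k(\Gamma_T)}.
\end{align*}
We consider the linear system
\begin{equation}\label{lin}
\begin{cases}
-\e^2\partial_t(m\,\partial_t\psi+\bb\cdot\nabla\psi)+\dv(A\nabla\psi-\e^2\bb\,\partial_t\psi)=f_0&\text{in }Y_T,\\
\partial_tz+\dv_\Gamma(z\bc)-\nu\cdot(A\nabla\psi-\e^2\bb\,\partial_t\psi)=f_1&\text{on }\Gamma_T,\\
Lz-\partial_t\psi-\bc\cdot\nabla_\Gamma\psi=f_2&\text{on }\Gamma_T,
\end{cases}
\end{equation}
where $\bc$ is tangent to $\Gamma$ and, on $\Gamma_j$,
\begin{equation}\label{L}
Lz=-\dv_\Gamma(A_\Gamma\nabla_\Gamma z)+c_0z+c_1\int_{\Gamma_j}c_1z .
\end{equation}
The coefficients are smooth in time and space, with bounded derivatives. The matrices $A$ and $A_\Gamma$ are symmetric, and $m,A,A_\Gamma\ge c$. We say that $(\mathrm C_{K,\lambda})$ holds, for $K\in\mathbb N_0$ and $\lambda\ge1$, if every coefficient $g\in\{m,\bb,A,\bc,A_\Gamma,c_0,c_1\}$ satisfies
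\[
|\partial_{t,y}^\alpha g|\le C_K\,\lambda^{(|\alpha|-2)_+},\qquad|\alpha|\le K+2 .
\]

\begin{theorem}\label{Thlin}
Assume $(\mathrm C_{0,1})$, and let $\e$ be small in terms of $c$ and $C_0$. For every regular $f$, the system \eqref{lin} has a unique regular solution. If $(\mathrm C_{K,\lambda})$ holds, then
\[
\sum_{k\le K}\lambda^{-k}\|Z\|_k\le C\,\mathfrak F,\qquad\mathfrak F:=\sum_{k\le K}\lambda^{-k}|f|_{k+2},
\]
with $C$ independent of $\lambda$.
\end{theorem}

\begin{proof}
1) \emph{Weak formulation.} Write $\psi_k=\partial_t^k\psi$, and likewise $z_k$ and $Z_k$. Let $\mathcal H=H^1(Y)\times H^1(\Gamma)$, with $\|Z\|_{\mathcal H}^2=\|\nabla\psi\|^2+\e^2\|\psi\|^2+\|z\|^2_{H^1(\Gamma)}$. The weak form of \eqref{lin} is
\begin{equation}\label{weak}
\e^2\big(\partial_t(m\psi_1+\bb\cdot\nabla\psi),\psi'\big)-\e^2(\bb\psi_1,\nabla\psi')+\langle z_1,\psi'\rangle-\langle\psi_1,z'\rangle+\fa(Z,Z')=\ff(Z')
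\end{equation}
for all $Z'=(\psi',z')\in\mathcal H$, where $\ff(Z')=-(f_0,\psi')+\langle f_1,\psi'\rangle+\langle f_2,z'\rangle$ and
\[
\fa(Z,Z')=(A\nabla\psi,\nabla\psi')+\langle Lz,z'\rangle+\langle\dv_\Gamma(z\bc),\psi'\rangle+\langle\psi,\dv_\Gamma(z'\bc)\rangle .
\]
The form $\fa$ is symmetric. By \eqref{H}, its $i$-th time derivative $\fa^{(i)}$ has norm $O(\lambda^{(i-1)_+})$ on $\mathcal H$ for $i\le K+1$. Similarly, $\ff^{(k)}$ and $\ff^{(k+1)}$ have norm $O(|f|_{k+2})$ at each time.

Let $\mathsf P$ project, on each $\Gamma_j$, onto the spherical harmonics of degree at most $l_0$. By \eqref{H},
$\|(1-\mathsf P)z\|_\Gamma+\|(1-\mathsf P)\psi\|_\Gamma\lesssim l_0^{-1/2}\|Z\|_{\mathcal H}$. Hence, for a fixed large $l_0$,
\begin{equation}\label{gard}
\fa(Z,Z)\ge c\|Z\|^2_{\mathcal H}-C\big(\e^2\|\psi\|^2+\|\mathsf Pz\|_\Gamma^2+\|\mathsf P\psi\|^2_\Gamma\big).
\end{equation}

Choose increasing finite-dimensional spaces $\mathcal H_n$ with dense union in $\mathcal H$, each containing all the pairs $(\chi\mathsf P\zeta,\mathsf P\zeta')$. Add $\e_n^2\langle z_2,z'\rangle$ to the left side of \eqref{weak}, where $0<\e_n\le\e$ and $\e_n\to0$. On $\mathcal H_n$ this gives a linear second-order differential system with a positive mass matrix, which has a smooth causal solution. We estimate this solution. For $k\le K$ let
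\[
E_k^2:=\e^2\|\psi_{k+1}\|^2+\e_n^2\|z_{k+1}\|^2_\Gamma+\|Z_k\|_{\mathcal H}^2,\qquad
\ell_k:=|f|_{k+2}+\sum_{i<k}\lambda^{k-i}\sup_{t\le T}E_i .
\]

2) \emph{Time derivatives.} Differentiate the equation $k$ times and take $Z'=Z_{k+1}$. The two terms $\pm\langle z_{k+1},\psi_{k+1}\rangle$ cancel, and so do the two terms $\pm\e^2(\bb\cdot\nabla\psi_{k+1},\psi_{k+1})$. The terms containing $m$ or $\e_n$, together with $\fa(Z_k,Z_{k+1})$, give
\[
\frac12\frac{d}{dt}\Big[\e^2(m\psi_{k+1},\psi_{k+1})+\e_n^2\|z_{k+1}\|_\Gamma^2+\fa(Z_k,Z_k)\Big]+O(E_k^2+\ell_kE_k).
\]
The terms $\e^2(\bb^{(i)}\cdot\nabla\psi_{k+1-i},\psi_{k+1})$ with $i\ge1$ are also $O(E_k^2+\ell_kE_k)$. Up to binomial coefficients, the remaining terms are, for $1\le i\le k$,
\begin{align*}
\fa^{(i)}(Z_{k-i},Z_{k+1})&=\tfrac d{dt}\fa^{(i)}(Z_{k-i},Z_k)-\fa^{(i+1)}(Z_{k-i},Z_k)-\fa^{(i)}(Z_{k+1-i},Z_k),\\
\e^2(\bb^{(i)}\psi_{k+1-i},\nabla\psi_{k+1})&=\tfrac d{dt}\e^2(\bb^{(i)}\psi_{k+1-i},\nabla\psi_k)-\e^2\big(\partial_t(\bb^{(i)}\psi_{k+1-i}),\nabla\psi_k\big),\\
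\ff^{(k)}(Z_{k+1})&=\tfrac d{dt}\ff^{(k)}(Z_k)-\ff^{(k+1)}(Z_k).
\end{align*}
In each line the differentiated quantity is $O(\ell_kE_k)$ and the rest is $O(E_k^2+\ell_kE_k)$. We integrate in time and use \eqref{gard} together with $\e\|\psi_k(t)\|\le\int_0^tE_k$. This gives
\begin{equation}\label{en}
E_k(t)^2\le C\Big(\ell_k^2+\int_0^tE_k^2\Big)+C'\big(\|\mathsf Pz_k(t)\|^2_\Gamma+\|\mathsf P\psi_k(t)\|_\Gamma^2\big).
\end{equation}
Here and below, $C'$ denotes a constant independent of $K$.

3) \emph{Low spherical harmonics.} Fix $t$. Test the $k$ times differentiated equation with the fixed pair $Z'=(\chi\mathsf Pz_k(t),-\mathsf P\psi_k(t))$ and integrate over $(0,t)$. We find
\begin{align*}
\|\mathsf Pz_k(t)\|_\Gamma^2+\|\mathsf P\psi_k(t)\|^2_\Gamma={}&-\e^2\big(\partial_t^k(m\psi_1+\bb\cdot\nabla\psi)(t),\psi'\big)-\e_n^2\langle z_{k+1}(t),z'\rangle\\
&+O\Big(\ell_k+\int_0^tE_k\Big)\|Z'\|_{\mathcal H}.
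\end{align*}
Since $\|\psi'\|_{H^1(Y)}+\|z'\|_{H^1(\Gamma)}\le C'(\|\mathsf Pz_k(t)\|_\Gamma+\|\mathsf P\psi_k(t)\|_\Gamma)$, it follows that
\[
\|\mathsf Pz_k(t)\|_\Gamma+\|\mathsf P\psi_k(t)\|_\Gamma\le C'\e E_k(t)+C\Big(\ell_k+\int_0^tE_k\Big).
\]
Insert this into \eqref{en} and absorb the term $C'\e^2E_k^2$. Gronwall's lemma yields $\sup E_k\lesssim\ell_k$, and by induction
\begin{equation}\label{Ek}
\lambda^{-k}\sup_{t\le T}E_k\lesssim\mathfrak F,\qquad k\le K .
\end{equation}
For every $K$, the condition $(\mathrm C_{K,\lambda})$ holds with some $\lambda$. Letting $n\to\infty$, we thus obtain a solution of \eqref{weak} which is smooth in time with values in $\mathcal H$ and satisfies \eqref{Ek} with $\e_n=0$. The same computation applies to any such solution, which proves uniqueness.

4) \emph{Space derivatives.} At a fixed time, put $[Z]_l:=\|\nabla\psi\|_{H^l(Y)}+\|z\|_{H^{l+1}(\Gamma)}$ and $[Z]_{-1}:=0$. Consider the elliptic system
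\[
\dv(A\nabla\psi)=g_0,\qquad\nu\cdot A\nabla\psi-\dv_\Gamma(z\bc)=g_1,\qquad Lz-\bc\cdot\nabla_\Gamma\psi=g_2 .
\]
Suppose that $[Z]_l<\infty$, $g_0,g_2\in H^l$ and $g_1\in H^{l+1/2}$. The third equation gives $z\in H^{l+3/2}$, the Neumann problem then gives $\nabla\psi\in H^{l+1}$, and finally $z\in H^{l+2}$. Moreover, for $l<K$,
\begin{equation}\label{ell}
[Z]_{l+1}\lesssim\|g_0\|_{H^l(Y)}+\|g_1\|_{H^{l+1/2}(\Gamma)}+\|g_2\|_{H^l(\Gamma)}+\sum_{l'\le l}\lambda^{l+1-l'}[Z]_{l'} .
\end{equation}
Indeed, apply the standard estimates for the Neumann problem and for $L$ on patches of unit size, subtracting from $\psi$ its local mean, and sum the squares. The $H^2$ estimates need only Lipschitz bounds on the coefficients. The higher ones follow by differentiation, and each derivative falling on a coefficient costs at most a factor $\lambda$. The two coupling terms are of lower order by half a derivative, so they are absorbed by interpolation.

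Now differentiate \eqref{lin} $i$ times in $t$ and apply \eqref{ell} to $Z_i$, with all the other terms on the right. For $k=i+l+1\le K$, Leibniz' rule, \eqref{H} and \eqref{Ek} give
\[
\lambda^{-k}[Z_i]_{l+1}\lesssim\mathfrak F+\lambda^{-k}\big([Z_{i+1}]_l+[Z_{i+2}]_{l-1}\big)+\sum_{i'+l'<k}\lambda^{-i'-l'}[Z_{i'}]_{l'} .
\]
Since $[Z_k]_0\lesssim E_k$, induction on $k$, and on $l$ for fixed $k$, shows that $\lambda^{-i-l}[Z_i]_l\lesssim\mathfrak F$ whenever $i+l\le K$. Together with \eqref{Ek}, this proves the theorem.
\end{proof}

\section{The Rayleigh--Plesset models}\label{S3}

\subsection{A bubble driven by a bounded potential}

With $b:=u-R\dot R$, equation \eqref{RP} becomes
\begin{equation}\label{Rb}
\dot R=\frac{u-b}R,\qquad\dot b=\frac{(u-b)^2}{2R^2}-Q_a(R),\qquad q=R(u-b),
\end{equation}
with $(R,b)=(a,0)$ for $t\le0$. This system makes sense for continuous $u$. We shall use the potential energy
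\[
W(R):=\Big(p_0+\frac{2\sigma}a\Big)\frac{a^{3\gamma}R^{3-3\gamma}}{3\gamma-3}+\frac{p_0}3R^3+\sigma R^2 ,
\]
which satisfies
\[
W'=-R^2Q_a,\qquad W\ge c(1+R^3),\qquad RW'\le-(3\gamma-3)W+C(R^2+R^3).
\]

\begin{lemma}\label{ode}
Let $u$ be continuous and causal, with $|u|\le M$ for $t\le T$, where $M\ge1$. Then \eqref{Rb} has a solution up to time $T$, and
\[
R+R^{-1}+|b|\le C_M,\qquad|q|\le CM^{3/2},
\]
where $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let $\bar u=u+M\in[0,2M]$, $\bar b=b+M$ and $G=\frac12R\bar b^2+W(R)$. From $R\dot R=\bar u-\bar b$ we get
\[
\dot G=\bar u\,\Big(\frac{(\bar u-\bar b)\bar b}{2R}+\frac{W'(R)}R\Big).
\]
Since $2(\bar u-\bar b)\bar b\le4M^2-\bar b^2$, the bracket is at most
\[
\frac{M^2}R-\frac{cG}{R^2}+C(1+R)\le\frac{M^4}{4cG}+CG^{1/3}.
\]
Hence $\dot G\le CG$ whenever $G\ge M^{5/2}$. As $G(0)\lesssim M^2$, we obtain $G\lesssim M^{5/2}$. This confines $(R,b)$ to a compact subset of $(0,\infty)\times\R$.

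Next, $\frac d{dt}R^2\le4M+2(2G/R)^{1/2}\lesssim M$ whenever $R\ge M^{1/2}$. Thus $R\lesssim M^{1/2}$, and $|q|\le2MR+(2RG)^{1/2}\lesssim M^{3/2}$.
\end{proof}

Let $\|g\|_{(\tau)}:=\sup_{t\le T}e^{-\tau t}|g|$, the supremum being also taken over any other variables. For $|u|,|\tilde u|\le M$, Lemma \ref{ode} and Gronwall's lemma give
\begin{equation}\label{lip}
\|R_a[u]-R_a[\tilde u]\|_{(\tau)}+\|q_a[u]-q_a[\tilde u]\|_{(\tau)}\le C_M\|u-\tilde u\|_{(\tau)},
\end{equation}
uniformly in $\tau\ge0$. If $u$ is smooth and $n\ge1$, then \eqref{Rb} shows that
\begin{equation}\label{der}
\partial_t^nq-R\,\partial_t^nu\quad\text{is a smooth function of }a,R,b,u,\dots,\partial_t^{n-1}u .
\end{equation}

\subsection{Proof of Theorem \ref{Th1}}\label{pf1}

1) \emph{A truncated equation.} For a causal $g$ define
\[
\cG_\mu g(t,x):=\int_{x'\ne x}\frac{g(t-|x-x'|,x',a)}{|x-x'|}\,d\mu(x',a).
\]
By \eqref{mu}, the region $|x-x'|<\varrho$ contributes at most $\Lambda'\varrho^{1/3}\sup|g|$. Hence $\cG_\mu$ preserves continuity. Since $e^{-\tau d}/d\le\tau^{-1/3}d^{-4/3}$, we also have $\|\cG_\mu g\|_{(\tau)}\le\Lambda'\tau^{-1/3}\|g\|_{(\tau)}$.

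Let $\vartheta_M\in C_c^\infty(\R)$ equal the identity on $[-M,M]$. By \eqref{lip}, if $\tau$ is large in terms of $M$ and $\Lambda'$, the right side of
\begin{equation}\label{trunc}
u=\ui-\cG_\mu\,q_a[\vartheta_M(u)]
\end{equation}
is a contraction with constant $1/2$ on bounded continuous causal functions. Increasing $\tau$ if necessary, \eqref{der} and induction on $n$ show that the Picard iterates satisfy
\[
\|\partial_t^nu^{(i+1)}\|_{(\tau)}\le C_{M,n}+\tfrac12\|\partial_t^nu^{(i)}\|_{(\tau)}.
\]
By interpolation, they converge uniformly with all their time derivatives. So the fixed point $u$ has continuous time derivatives, with $|\partial_t^nu|\le C_{M,n}$.

2) \emph{Energy on light cones.} Suppose that $|u|\le M$ up to a time $t_1\le T$, so that \eqref{eff} holds for $t\le t_1$. The constants in this step and the next do not depend on $M$. The energy $e=\frac12R^3\dot R^2+W(R)$ satisfies $\partial_te=q\,\partial_tu$ and $|q|\le(2Re)^{1/2}\lesssim e$.

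Fix $x_0\in\R^3$ and $t_0\le t_1$, and let $v=u-\ui$. We claim that
\begin{equation}\label{cone}
\int\!\!\int_{-\infty}^{t_0-|x-x_0|}q\,\partial_tv\;dt\,d\mu(x,a)\le0 .
\end{equation}
Indeed, $(\partial_t^2-\Delta)v=-4\pi g$, where $g=\int_Iq\,\mu(\cdot,da)$. After mollification in $x$ we have smooth causal functions with $(\partial_t^2-\Delta)v_\eta=-4\pi g_\eta$. The integral of $\partial_tv_\eta\,(\partial_t^2-\Delta)v_\eta$ over $\{t<t_0-|x-x_0|\}$ is the energy flux through the mantle of this cone, and is nonnegative. Since $q$ and $\partial_tv$ are continuous, removing the mollification gives \eqref{cone}.

Consequently $\mathfrak e(t):=\int e(t-|x-x_0|,x,a)\,d\mu$ satisfies $\mathfrak e(t_0)\le C+C\int_0^{t_0}\mathfrak e$, so $\mathfrak e\le C$. From $|\partial_tR^{5/2}|\lesssim e^{1/2}$ we get $R^5(t)\lesssim1+\int_0^te$ for $t\ge0$. Also $|q|^{5/3}\lesssim(Re)^{5/6}\lesssim R^5+e$. Therefore
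\begin{equation}\label{53}
\int|q(t_0-|x-x_0|,x,a)|^{5/3}\,d\mu\le C .
\end{equation}

3) \emph{Removal of the truncation.} Let $M_1=1+\sup_{t\le t_1}|u|$, and split $\cG_\mu q(t_0,x_0)$ at $|x-x_0|=\varrho$. In the inner part we use Lemma \ref{ode}. In the outer part we use H\"older's inequality, \eqref{53} and $\int_{|x-x_0|\ge\varrho}|x-x_0|^{-5/2}d\mu\le\Lambda'\varrho^{-7/6}$. This gives
\[
M_1\lesssim1+M_1^{3/2}\varrho^{1/3}+\varrho^{-7/15}.
\]
The choice $\varrho=M_1^{-15/8}$ yields $M_1\lesssim M_1^{7/8}$. Hence $M_1\le M_*$, where $M_*$ depends only on $T$ and $\Lambda'$.

If $M>M_*$, continuity in $t_1$ shows that the truncation is never active. Thus $u$ solves \eqref{eff} up to time $T$, and Lemma \ref{ode} bounds $R$ and $1/R$. Any continuous causal solution of \eqref{eff} solves \eqref{trunc} for large $M$, which proves uniqueness. Since $T$ is arbitrary, the proof is complete.\qed

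\subsection{The mean-field limit of the Foldy--Lax system}

\begin{lemma}\label{mf}
1) Under the assumptions of Theorem \ref{Th3}, $\mu$ satisfies \eqref{mu} with $\Lambda'=5\Lambda$, and
\[
\max_j\sup_{t\le T}|u_j(t)-u(t,x_j)|\to0 .
\]
2) There is $\e_0>0$ such that $1/R_j$ and each derivative of $u_j$, $R_j$ and $q_j$ are bounded for $t\le T$, uniformly over $j$, $\e<\e_0$ and all admissible configurations.
\end{lemma}

\begin{proof}
1) By \eqref{sum}, $\int\max(|x-x'|,\varrho)^{-4/3}d\mu_\e\le5\Lambda+\e\varrho^{-4/3}$. Letting $\e\to0$ and then $\varrho\to0$ gives \eqref{mu}. Next, for continuous causal $g$,
\begin{equation}\label{quad}
\e\sum_{i\ne j(x)}\frac{g(t-|x-x_i|,x_i,a_i)}{|x-x_i|}\longrightarrow\cG_\mu g(t,x)\qquad\text{uniformly for }t\le T,\ x\in\R^3 .
\end{equation}
To see this, replace the denominator by $\max(|x-x'|,\varrho)$ on both sides and restore the omitted term. The error is $O(\varrho^{1/3}+\e/\varrho)$. The resulting integrands form a bounded equicontinuous family on $D\times I$, on which weak convergence is uniform.

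The equation \eqref{trunc} for the measure $\mu_\e$, posed only at the centres, is the truncation of \eqref{FL}. By \eqref{sum}, Step 1 of Subsection \ref{pf1} applies to it with the same constants. Take $M=M_*+1$. By \eqref{quad}, the functions $u(\cdot,x_j)$ solve this equation up to $o(1)$, so they lie within $o(1)$ of its fixed point. For small $\e$ the fixed point is therefore bounded by $M$, and it coincides with $(u_j)$.

2) Every sequence of admissible configurations with $\e\to0$ has a subsequence along which $\mu_\e$ converges weakly. By 1) and an argument by contradiction, $|u_j|\le M_*+1$ for all admissible configurations once $\e$ is small. The remaining bounds follow from Step 1 of Subsection \ref{pf1} and Lemma \ref{ode}.
\end{proof}

\section{The free-boundary problem and its asymptotic solutions}\label{S4}

\subsection{The dilated problem}

Set $\phi(t,y):=\e^{-2}\Phi(t,\e y)$. Then
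\[
H=\e^2h,\qquad h=-\partial_t\phi-\tfrac12|\nabla\phi|^2,\qquad\rho=\Pi'(\e^2h),\qquad p^\e=\pi_\e(h):=\e^{-2}\Pi(\e^2h).
\]
The first equation of \eqref{euler} becomes $\mathcal E=0$, where
\[
\mathcal E:=\partial_t\rho+\dv(\rho\nabla\phi)-\e^2s(t,\e y).
\]
By Lemma \ref{mf} we may fix $M\ge1$ with $1/M\le R_j\le M$. In Section \ref{S2} we take $r_*=6M$ and $|\chi'|\le1/(4M)$. If $|r_j-R_j|\le1/(2M)$, the map
\[
X(t,y_j+r\theta):=y_j+\big(r+\chi(r)(r_j(t,\theta)-1)\big)\theta,
\]
extended by the identity outside $\cN$, is a diffeomorphism of $Y$ onto the dilated liquid region. Let
\[
J:=\det\nabla X,\qquad\bw:=(\nabla X)^{-1}\big((\nabla\phi)\circ X-\partial_tX\big).
\]
From now on, $\rho$, $h$, $\nabla\phi$ and $\mathcal E$ are composed with $X$ whenever they appear in a formula on $Y$ or $\Gamma$, and $\kappa$ is the curvature of the dilated interface. By the Piola identity, \eqref{euler} amounts to the vanishing of
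\begin{align}
F_0&:=J\mathcal E=\partial_t(J\rho)+\dv(J\rho\,\bw)-\e^2s(t,\e y),\nonumber\\
F_1&:=-J\rho\,\nu\cdot\bw=r_j^2\rho\,\big(\partial_tr_j-(\theta-r_j^{-1}\nabla_\theta r_j)\cdot\nabla\phi\big),\label{F}\\
F_2&:=\pi_\e(h)+\sigma\kappa-P_{a_j}\Big(\frac13\int_{\mathbb S^2}r_j^3\,d\theta\Big).\nonumber
\end{align}
The approximate solution consists of the spheres $r_j=R_j$, with the associated map $X^{\rm a}$, and of
\[
\phi^{\rm a}(t,y):=\ui(t,\e y)-\sum_i\frac{q_i(t-\e|y-y_i|)}{|y-y_i|}.
\]
We look for a solution of the form
\[
\phi\circ X=\phi^{\rm a}\circ X^{\rm a}+w,\qquad r_j=R_j+\xi|_{\Gamma_j},
\]
and regard $F=(F_0,F_1,F_2)$ as a function of the causal pair $U=(w,\xi)$.

\begin{lemma}\label{res}
For every $k$, $|F(0)|_k\lesssim\delta$.
\end{lemma}

\begin{proof}
Let $g(y):=\e+\sum_i|y-y_i|^{-2}$. At distance at least $1/(2M)$ from all the centres, \eqref{sum} gives $\sum_i|y-y_i|^{-1}\lesssim1$. Hence, in that region,
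\begin{equation}\label{pa}
|\partial^\alpha\phi^{\rm a}|\lesssim1,\qquad|\partial^\alpha\nabla\phi^{\rm a}|\lesssim g\lesssim1 .
\end{equation}
Moreover, $\phi^{\rm a}$ is supported in $|y|\le C/\e$. By H\"older's inequality,
\[
\Big(\sum_i|y-y_i|^{-2}\Big)^4\le\Big(\sum_i|y-y_i|^{-1}\Big)^3\sum_i|y-y_i|^{-5}.
\]
Integrating over the part of that region where $|y|\le C/\e$, we obtain
\begin{equation}\label{g4}
\int g^4\,dy\lesssim N .
\end{equation}
Since $\Delta\phi^{\rm a}=\e^2(\partial_t^2\phi^{\rm a}+s)$, the residual of $\phi^{\rm a}$ is
\[
\mathcal E=\e^2(\rho-\Pi'')\,\partial_t^2\phi^{\rm a}+\e^2(\rho-1)s-\e^2\Pi''\big(2\nabla\phi^{\rm a}\cdot\nabla\partial_t\phi^{\rm a}+\nabla^2\phi^{\rm a}(\nabla\phi^{\rm a},\nabla\phi^{\rm a})\big),
\]
where $\Pi''$ is evaluated at $\e^2h$. Both $\rho-1$ and $\Pi''-1$ are $O(\e^2)$ with all their derivatives, so $|\partial^\alpha\mathcal E|\lesssim\e^2g^2$. By \eqref{dual} and \eqref{g4}, the contribution of $F_0(0)$ is $O(\e N^{1/2})$, which is $O(\delta)$.

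For $1/(2M)\le|y-y_j|\le r_*$, equation \eqref{FL} gives
\[
\phi^{\rm a}=u_j(t)-\frac{q_j(t)}{|y-y_j|}+O\Big(\e+\sum_{i\ne j}|y_i-y_j|^{-2}\Big),
\]
also after any number of differentiations. Here
\begin{equation}\label{d2}
\sum_{i\ne j}|y_i-y_j|^{-2}\le\e^2\Big(\sum_{i\ne j}d_{ij}^{-\beta}\Big)^{2/\beta}\lesssim\e^{2-2/\beta}.
\end{equation}
On $|y-y_j|=R_j$, the explicit radial term has normal derivative $\dot R_j$ and enthalpy $R_j\ddot R_j+\frac32\dot R_j^2-\dot u_j=Q_{a_j}(R_j)$. Since $\pi_\e(h)=h+O(\e^2)$, all the derivatives of $F_1(0)$ and $F_2(0)$ are $O(\e^{2-2/\beta})$. Summing the squares over the $N$ spheres completes the proof.
\end{proof}

\subsection{The linearized operator}

\begin{lemma}\label{tame}
There is $c_*>0$ such that, for small $\e$ and every regular $U$ with $\|U\|_{20}\le c_*$, there is a linear bijection $\mathcal A(U)$ from regular pairs to regular triples with the following properties. For every $k$ and every regular $V$,
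\begin{align}
|F(U)|_k&\lesssim\delta+\|U\|_{k+10},\label{N1}\\
\|V\|_k&\lesssim|\mathcal A(U)V|_{k+10}+\|U\|_{k+10}\,|\mathcal A(U)V|_{10},\label{N2}\\
|F'(U)V-\mathcal A(U)V|_{10}&\lesssim|F(U)|_{20}\,\|V\|_{20},\qquad|F'(U)V|_{10}\lesssim\|V\|_{20}.\label{N3}
\end{align}
If also $\|V\|_{20}\le c_*$, then
\begin{equation}\label{N4}
|F(U+V)-F(U)-F'(U)V|_{10}\lesssim\|V\|_{20}^2 .
\end{equation}
\end{lemma}

\begin{proof}
1) \emph{Nonlinear estimates.} Let $\mathbf U$ denote the list $(\nabla w,\e\,\partial_tw)$, completed in $\cN$ by $(\xi,\partial_t\xi,\nabla_\Gamma\xi)$. The density depends on $\partial_tw$ only through $\e^2h$. Therefore
\[
F_0(U)-F_0(0)=\partial_t\big(G_1(t,y,\mathbf U)+\e\,G_2(t,y,\mathbf U)\big)+\dv G_3(t,y,\mathbf U),
\]
where $G_1$ is supported in $\overline\cN$. The functions $G_i$ vanish at $\mathbf U=0$, and by \eqref{pa} their derivatives are bounded uniformly in $\e$ for small $\mathbf U$. By \eqref{dual}, the $H_\e^{-1}$ norms of the three terms are bounded by ordinary Sobolev norms of the $G_i$.

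The functions $F_1$ and $F_2$ depend smoothly, and uniformly in $\e$, on the traces of $\partial_tw$ and $\nabla w$, on the derivatives of $\xi$ of order at most two, and on $\int r_j^3\,d\theta$. The traces are controlled by \eqref{H}. Hence Lemma \ref{res} and the product and composition estimates of Subsection \ref{tools} give \eqref{N1}, \eqref{N4} and the second bound in \eqref{N3}.

2) \emph{The derivative of $F$.} Let $V=(\tilde w,\tilde\xi)$. The corresponding variation of $X$ is $\tilde X=\chi\tilde\xi\theta$. We introduce
\begin{equation}\label{good}
\psi:=\tilde w-\tilde X\cdot\nabla\phi,\qquad z:=r_j^2\rho\,\tilde\xi .
\end{equation}
Then $V$ is the sum of the variation $\psi\circ X^{-1}$ of $\phi$ at fixed $X$ and of the variation $\tilde X$ at fixed $\phi$. For the latter, extend $\phi$ smoothly across the interfaces; the result does not depend on the extension. Define
\[
m:=J\,\Pi''(\e^2h),\qquad\bb:=m\bw,\qquad A:=J\rho\,(\nabla X)^{-1}(\nabla X)^{-T}-\e^2m\,\bw\otimes\bw,
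\]
and let $\bc$ be the tangential part of $\bw$ on $\Gamma$.

At fixed $X$, the variation of $h$ is $-(\partial_t\psi+\bw\cdot\nabla\psi)$. So the variations of $J\rho$ and $J\rho\bw$ are
\[
-\e^2(m\,\partial_t\psi+\bb\cdot\nabla\psi)\qquad\text{and}\qquad A\nabla\psi-\e^2\bb\,\partial_t\psi,
\]
and the variation of $F_2$ is $-\rho(\partial_t\psi+\bw\cdot\nabla\psi)$.

At fixed $\phi$, the variation of $F_0=J\mathcal E$ is $\dv(F_0(\nabla X)^{-1}\tilde X)$, by the Piola identity. To treat $F_1$, let $\mathsf j_r$ and $\mathsf j_\theta$ be the radial and angular parts of $\rho\nabla\phi$ in polar coordinates about $y_j$. Then
\[
F_1=\big(r^2\rho\,\partial_tr_j-r^2\mathsf j_r+r\,\mathsf j_\theta\cdot\nabla_\theta r_j\big)\big|_{r=r_j},\qquad
r^2\mathcal E=\partial_t(r^2\rho)+\partial_r(r^2\mathsf j_r)+\dv_\theta(r\,\mathsf j_\theta).
\]
Since $X$ preserves $\theta$, we have $\mathsf j_\theta=\rho\,r_j\bc$ on the interface. The chain rule now shows that the variation of $F_1$ is
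\[
\partial_tz+\dv_\Gamma(z\bc)-r_j^2\tilde\xi\,\mathcal E .
\]
Finally, let $S$ be the dilated interface and $\eta=\tilde\xi\,\theta\cdot n$ its normal displacement, so that $z\,d\theta=\rho\,\eta\,dS$. The variation of $\kappa$ is $-\Delta_S\eta-|\mathrm{II}|^2\eta+\tilde X\cdot\nabla_S\kappa$, where $\mathrm{II}$ is the second fundamental form. Hence the variation of $F_2$ is $\rho Lz$, where
\[
\rho Lz:=-\sigma\Delta_S\eta+\Big(\frac{\theta\cdot(\rho\nabla h+\sigma\nabla_S\kappa)}{\theta\cdot n}-\sigma|\mathrm{II}|^2\Big)\eta-P_{a_j}'\int\eta\,dS .
\]
Since $\langle Lz,z'\rangle=\int(\rho Lz)\,\eta'\,dS$, the operator $L$ is symmetric in $L^2(\Gamma)$. It therefore has the form \eqref{L}, with $c_1=(-P'_{a_j})^{1/2}/\rho$, and $A_\Gamma\ge c$ because $\sigma>0$.

Define $\mathcal A(U)V:=(f_0,f_1,\rho f_2)$, where $f_0,f_1,f_2$ are the left sides of \eqref{lin} evaluated at \eqref{good}. Using $\nu\cdot\bw=-F_1/(J\rho)$, we have shown that
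\[
F'(U)V-\mathcal A(U)V=\Big(\dv\big(F_0(\nabla X)^{-1}\tilde X\big),\ -\frac{r_j^2\tilde\xi}JF_0,\ \frac{\partial_\nu\psi}JF_1\Big).
\]
These terms are bilinear in $(F(U),V)$ and are supported in $\overline\cN$. This gives the first bound in \eqref{N3}.

3) \emph{The inverse.} The coefficients involve at most three derivatives of $U$, and $m,A\ge c$ for small $\e$ and $c_*$. So Theorem \ref{Thlin} applies, and $\mathcal A(U)$ is bijective. Take $\lambda=(1+\|U\|_{k+10})^{1/k}$, or $\lambda=1$ if $k=0$. Interpolation gives $\|U\|_{i+10}\lesssim\lambda^i$ for $i\le k$, and then \eqref{sob} and the chain rule give $(\mathrm C_{k,\lambda})$. The same bounds hold for $1/\rho$ and for the coefficients of the change of unknowns \eqref{good} and of its inverse. With $f=\mathcal A(U)V$, Theorem \ref{Thlin} and interpolation yield
\[
\|V\|_k\lesssim\sum_{i\le k}\lambda^{k-i}|f|_{i+2}\lesssim|f|_{k+2}+\lambda^k|f|_2 .
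\]
This implies \eqref{N2}.
\end{proof}

\subsection{Proof of Theorem \ref{Th2}}

1) \emph{Existence.} Fix $k\ge\max(40,n+3)$ and $K=10k+20$. Let $S_\Theta$ be the smoothing operators of Subsection \ref{tools}. Starting from $U_0=0$ and a large number $\Theta_0$, define
\[
V_i:=-\mathcal A(U_i)^{-1}F(U_i),\qquad U_{i+1}:=U_i+S_{\Theta_i}V_i,\qquad\Theta_{i+1}:=\Theta_i^{3/2}.
\]
Put $e_i:=|F(U_i)|_{10}$, $B_i:=\delta+\|U_i\|_K$ and $\alpha_i:=e_i^{9/10}B_i^{1/10}$.

As long as $\|U_i\|_{20}\le c_*$ and $e_i\le1$, the estimates \eqref{N1} and \eqref{N2} give $\|V_i\|_0\lesssim e_i$ and $\|V_i\|_{10k}+|F(U_i)|_{110}\lesssim B_i$. By interpolation,
\[
\|V_i\|_k+|F(U_i)|_{20}\lesssim\alpha_i .
\]
We have
\begin{align*}
F(U_{i+1})={}&\big[F(U_{i+1})-F(U_i)-F'(U_i)S_{\Theta_i}V_i\big]\\
&+F'(U_i)(S_{\Theta_i}-1)V_i+\big(F'(U_i)-\mathcal A(U_i)\big)V_i .
\end{align*}
If $\alpha_i$ is small, \eqref{N3}, \eqref{N4} and \eqref{smooth} therefore give
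\begin{equation}\label{rec}
B_{i+1}\le C\Theta_i^{20}B_i,\qquad e_{i+1}\le C\alpha_i^2+C\Theta_i^{20-10k}B_i .
\end{equation}
Fix $\Theta_0\ge2$ with $\Theta_0^5\ge C$. Then fix $C_1\ge\max(1,2C)$ with $e_0\le C_1\delta\,\Theta_0^{-50}$, using Lemma \ref{res}. We claim that, for small $\delta$ and all $i$,
\[
B_i\le\delta\,\Theta_i^{50},\qquad e_i\le C_1\delta\,\Theta_i^{-50}.
\]
Suppose that this holds up to the index $i$. Then $\alpha_l\le C_1\delta\,\Theta_l^{-40}$ for $l\le i$, so $\sum_{l\le i}\|S_{\Theta_l}V_l\|_k\lesssim\delta$ uniformly in $i$. Thus all the smallness conditions used above hold. By \eqref{rec}, $B_{i+1}\le\delta\,\Theta_i^{75}$ and
\[
e_{i+1}\le CC_1^2\delta^2\Theta_i^{-80}+C\delta\,\Theta_i^{-330}\le C_1\delta\,\Theta_i^{-75},
\]
which proves the claim. Hence $U_i$ converges to a causal $U$ with
\begin{equation}\label{U}
F(U)=0,\qquad\|U\|_k\lesssim\delta .
\end{equation}
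This is a classical solution of \eqref{euler}.

2) \emph{Uniqueness.} Let $U+V$ be another zero of $F$, with $\|V\|_{40}<\infty$. All the estimates above hold on $(-\infty,t_1)$, with constants independent of $t_1\le T$, and those used next extend to $U$ and $V$ by density. Since $F(U)=0$, we have $\mathcal A(U)=F'(U)$. As long as $\|V\|_{20}\le c_*$, \eqref{N2} and \eqref{N4} give
\[
\|V\|_0\lesssim\|V\|_{20}^2\lesssim\|V\|_0\|V\|_{40}.
\]
So $\|V\|_{40}$ is either zero or bounded below by a fixed constant. It is continuous in $t_1$ and vanishes at $t_1=0$; hence $V=0$.

3) \emph{The estimates.} The first bound in \eqref{main} follows from \eqref{U} and the Sobolev embedding on each sphere. For the second, note that $p^{\rm pt}(t,\e y)=-\partial_t\phi^{\rm a}(t,y)$. Outside the balls $B(y_j,r_*)$ we have $\phi=\phi^{\rm a}+w$, and so
\begin{equation}\label{pp}
p^\e-p^{\rm pt}=-\partial_tw-\tfrac12|\nabla\phi^{\rm a}+\nabla w|^2+O(\e^2h^2).
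\end{equation}
By \eqref{U}, \eqref{pa} and \eqref{g4}, the $L^2(dy)$ norm of the right side is $O(\delta/\e+N^{1/2})$ at each time. In the liquid inside these balls both pressures are bounded, and the total volume is $O(N)$. Since $N^{1/2}\le\delta/\e$, returning to $x=\e y$ gives the bound $C\e^{3/2}\cdot\delta/\e$.\qed

\subsection{Proof of Theorem \ref{Th3}}

The convergence of the radii follows from \eqref{main}, Lemma \ref{mf} and \eqref{lip}.

Let $q(t,x,a)=q_a[u(\cdot,x)](t)$. By \eqref{lip}, $q_j-q(\cdot,x_j,a_j)$ tends to zero uniformly. Its second derivative is uniformly bounded, so its first derivative also tends to zero. Apply \eqref{quad} to $g=\partial_tq$, and estimate the term $j(x)$ of \eqref{delta} separately. We obtain
\begin{equation}\label{last}
|p^{\rm pt}(t,x)-p(t,x)|\le\frac{C\e}{|x-x_{j(x)}|}+o(1).
\end{equation}
The left side is bounded in the liquid and is supported in a fixed ball. It tends to zero uniformly outside $\bigcup_jB(x_j,\e^{1/2})$, a set of volume $O(\e^{1/2})$. Together with \eqref{main}, this proves the convergence in $L^2$.

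It remains to prove \eqref{ptw}. If $|x-x_{j(x)}|\le\e r_*$, it holds because $p^\e$ and $p$ are bounded. Elsewhere we use \eqref{pp}. By \eqref{sob} and \eqref{U}, $|\partial_tw|+|\nabla w|\lesssim\delta$. By \eqref{pa}, \eqref{sum} and the computation \eqref{d2},
\[
|\nabla\phi^{\rm a}|^2\lesssim\frac{\e}{|x-x_{j(x)}|}+\e^{2-2/\beta}.
\]
Combining these bounds with \eqref{last} gives \eqref{ptw}.\qed

\appendix

\section{Uniform Sobolev estimates and random configurations}

\subsection{A trace inequality}

\begin{lemma}\label{hardy}
The inequality \eqref{H} holds for all admissible configurations and small $\e$.
\end{lemma}

\begin{proof}
Let $\omega_j$ be the normalized surface measure of $\Gamma_j$, and $m_j=\int\psi\,d\omega_j$. By Poincar\'e's inequality, the $H^1$ norm of $\psi-m_j$ on the shell $1<|y-y_j|<r_*$ is controlled by the $L^2$ norm of $\nabla\psi$ there. Extend $\psi-m_j$ from the shell to the inner ball and add $m_j$ back. This extends $\psi$ to $\R^3$ with $\|\nabla\psi\|_{L^2(\R^3)}\lesssim\|\nabla\psi\|$, and Sobolev's inequality gives the $L^6$ bound.

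It remains to estimate $\sum m_j^2$. By Newton's theorem, the measure $\omega=\sum m_j\omega_j$ satisfies
\[
4\pi\|\omega\|^2_{\dot H^{-1}(\R^3)}=\sum_jm_j^2+\sum_{i\ne j}\frac{\e\,m_im_j}{d_{ij}}\le(1+5\Lambda)\sum_jm_j^2,
\]
where we used \eqref{sum}. Hence $\sum m_j^2=\int\psi\,d\omega\lesssim\|\nabla\psi\|\,(\sum m_j^2)^{1/2}$.
\end{proof}

\subsection{Interpolation, composition and smoothing}\label{tools}

Applying one fixed Seeley extension operator on each shell gives an extension from $Y$ to $\R^3$ which is bounded in $L^\infty$ and in every $H^k$, uniformly in $N$. Consequently the trace, interpolation, product and composition estimates (see \cite[Chapters 4 and 13]{Tay}) hold on $Y_T$ with uniform constants. On $\Gamma_T$ they follow by summation over the spheres. In particular,
\[
\|G(\cdot,\mathbf U)\|_{H^k}\lesssim\|\mathbf U\|_{H^k}
\]
for bounded $\mathbf U$, whenever $G$ has bounded derivatives and $G(\cdot,0)=0$. Both scales $\|\cdot\|_k$ and $|\cdot|_k$ satisfy the interpolation inequalities, since each of their summands does. The local Sobolev embedding and the $L^6$ bound in \eqref{H} give
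\begin{equation}\label{sob}
\|w\|_{C^k(Y_T)}+\|\xi\|_{C^k(\Gamma_T)}\lesssim\|(w,\xi)\|_{k+3}.
\end{equation}

Given $K$, we define $S_\Theta$ for $\Theta\ge1$ as follows. Extend $w$ to the balls as above and convolve in $(t,y)$, at scale $1/\Theta$, with a smooth compactly supported kernel. The kernel has integral one, has vanishing moments of orders $1,\dots,K$, and is supported in $\{t>0\}$. Convolve $\xi$ in time in the same way, and project it onto the spherical harmonics of degree at most $\Theta$.

These operations use only past values and preserve causality. By \eqref{H}, the extension is also bounded for the norms $\|\nabla w\|_{H^k}$. The usual estimates for mollifiers therefore give, for $0\le k\le l\le K$,
\begin{equation}\label{smooth}
\|S_\Theta U\|_l\lesssim\Theta^{l-k}\|U\|_k,\qquad\|U-S_\Theta U\|_k\lesssim\Theta^{k-l}\|U\|_l .
\end{equation}

\subsection{Random configurations}\label{random}

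Let $x_1,\dots,x_N$, with $N=\lfloor1/\e\rfloor$, be independent with a common bounded density on $D$. Let $\beta<3/2$, and choose $\alpha\in(2/3,1/\beta)$. The probability that some $d_{ij}$ is smaller than $\e^\alpha$ is $O(\e^{3\alpha-2})$.

Put $\tau=\e^{1-\alpha\beta}$. Conditionally on $x_j$, the variables $\min(\e d_{ij}^{-\beta},\tau)$, $i\ne j$, are independent and lie in $[0,\tau]$. The sum of their expectations is at most a constant $C_2$. By Chernoff's inequality, their sum exceeds $3C_2$ with probability at most $e^{-C_2/\tau}$. A union bound over $j$ shows that \eqref{adm} holds, with $\Lambda=\max(1,3C_2)$, with probability tending to one.

If the pairs $(x_j,a_j)$ are independent with law $\mu$, the law of large numbers also gives $\mu_\e\to\mu$ weakly in probability. Passing to almost surely convergent subsequences yields the probabilistic form of Theorem \ref{Th3}.

\begin{thebibliography}{99}

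\bibitem{Ali} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989).

\bibitem{ACCS} H. Ammari, D. P. Challa, A. P. Choudhury, M. Sini, The equivalent media generated by bubbles of high contrasts: volumetric metamaterials and metasurfaces, \emph{Multiscale Model. Simul.} 18 (2020).

\bibitem{AFGLZ} H. Ammari, B. Fitzpatrick, D. Gontier, H. Lee, H. Zhang, Minnaert resonances for acoustic waves in bubbly media, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).

\bibitem{AZ} H. Ammari, H. Zhang, Effective medium theory for acoustic waves in bubbly fluids near Minnaert resonant frequency, \emph{SIAM J. Math. Anal.} 49 (2017).

\bibitem{BGV} C. Burtea, D. G\'erard-Varet, Weak solutions of a viscous model for fluid-bubbles interaction, arXiv:2507.21850.

\bibitem{CMPT} R. E. Caflisch, M. J. Miksis, G. C. Papanicolaou, L. Ting, Effective equations for wave propagation in bubbly liquids, \emph{J. Fluid Mech.} 153 (1985).

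\bibitem{CP} K. W. Commander, A. Prosperetti, Linear pressure waves in bubbly liquids: comparison between theory and experiments, \emph{J. Acoust. Soc. Am.} 85 (1989).

\bibitem{CHS} D. Coutand, J. Hole, S. Shkoller, Well-posedness of the free-boundary compressible 3-D Euler equations with surface tension and the zero surface tension limit, \emph{SIAM J. Math. Anal.} 45 (2013).

\bibitem{DL} M. M. Disconzi, C. Luo, On the incompressible limit for the compressible free-boundary Euler equations with surface tension in the case of a liquid, \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{Foldy} L. L. Foldy, The multiple scattering of waves I, \emph{Phys. Rev.} 67 (1945).

\bibitem{HMS} M. Hillairet, H. Mathis, N. Seguin, Analysis of compressible bubbly flows. Part II: derivation of a macroscopic model, arXiv:2203.14602.

\bibitem{Jor} K. J\"orgens, Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen, \emph{Math. Z.} 77 (1961).

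\bibitem{LH} F. Lespagnol, M. Hillairet, Existence of solutions for an interaction problem between a bubble and a compressible viscous fluid, arXiv:2604.08198.

\bibitem{LS1} L. Li, M. Sini, Uniform resolvent estimates for subwavelength resonators: the Minnaert bubble case, arXiv:2406.02192.

\bibitem{LS2} L. Li, M. Sini, A time-domain pressure-interface model for gas bubble dynamics with surface tension: well-posedness, classical limits, and resonance branches, arXiv:2607.06064.

\bibitem{MPS} A. Mantile, A. Posilicano, M. Sini, On the origin of Minnaert resonances, \emph{J. Math. Pures Appl.} 165 (2022); arXiv:2110.03043.

\bibitem{Moser} J. Moser, A new technique for the construction of solutions of nonlinear differential equations, \emph{Proc. Natl. Acad. Sci. USA} 47 (1961).

\bibitem{MS} A. Mukherjee, M. Sini, Dispersive effective model in the time-domain for acoustic waves propagating in bubbly media, \emph{SIAM J. Appl. Math.}

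\bibitem{NR} V. Nikoli\'c, T. Rauscher, Mathematical models for nonlinear ultrasound contrast imaging with microbubbles, arXiv:2408.06108.

\bibitem{SW} A. M. Shapiro, M. I. Weinstein, Radiative decay of bubble oscillations in a compressible fluid, \emph{SIAM J. Math. Anal.} 43 (2011).

\bibitem{Tay} M. E. Taylor, \emph{Partial Differential Equations I, III}, 2nd ed., Springer, 2011.

\bibitem{vW} L. van Wijngaarden, On the equations of motion for mixtures of liquid and gas bubbles, \emph{J. Fluid Mech.} 33 (1968).

\bibitem{Zeh} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, \emph{Comm. Pure Appl. Math.} 28 (1975).

\bibitem{Zou} L. Zou, Almost global existence and nonlinear asymptotic stability for bubble dynamics in inviscid compressible liquid, arXiv:2401.16495.

\end{thebibliography}

\end{document}
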